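\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Cb}{\mathbf{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\ab}{\mathbf{a}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\title[Cylindrical tangent cones over quadratic cones]{Uniqueness and logarithmic convergence for cylindrical tangent cones over quadratic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

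\begin{abstract}
We consider minimal hypersurfaces near a point where one tangent cone is $C\times\R^k$ with multiplicity one, $C$ being an area minimizing quadratic cone. We prove that this tangent cone is unique for every $k$, which was known for $k=1$. The borderline case is that of the 7 dimensional cones over $\Sb^3\times\Sb^3$ and $\Sb^2\times\Sb^4$, for which the cylinder has non integrable Jacobi fields. There we show that the convergence at scale $\rho$ is either polynomial or of exact order $1/|\log\rho|$. We also construct area minimizing hypersurfaces of $\R^9$ with the second behavior. Their slice at height $y$ is close to a Hardt--Simon hypersurface of size
$$\lambda(y)\sim\frac{3\pi}{8b}\,\frac{|y|}{|\log|y||},$$
where $b>0$ is given by the second term in the tail of the Hardt--Simon foliation.
\end{abstract}

\maketitle

\section{Introduction.}

We consider minimal hypersurfaces with singularities, that is, integral $N$-varifolds $M$ in a smooth Riemannian manifold of dimension $N+1$ which satisfy
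\begin{equation}\label{eq:stat}
\int \operatorname{div}_M V\,d\mu_M=0
\end{equation}
for all compactly supported vector fields $V$. In $\R^{N+1}$, equation \eqref{eq:stat} is invariant under dilations. Let $0\in M$ and set, in normal coordinates,
$$M_s=e^sM .$$
By the monotonicity formula, $M_s$ converges along subsequences $s\to+\infty$ to stationary cones, the tangent cones of $M$ at $0$. Two basic questions are whether the limit depends on the subsequence, and how fast it is reached.

Suppose first that one tangent cone has multiplicity one and an isolated singularity. Allard and Almgren \cite{AA} proved uniqueness, with a polynomial rate, when its Jacobi fields of degree one are integrable. Simon \cite{S83} removed this assumption, at the price of a logarithmic rate. Adams and Simon \cite{AS} showed that such rates do occur for certain non integrable cones.

Much less is known when the singularity of the cone is not isolated. The model cases are the cylinders
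$$\Cb=C\times\R^k,\qquad C=C_{p,q}=\big\{x=(x',x'')\in\R^{p+1}\times\R^{q+1}:\ q|x'|^2=p|x''|^2\big\},$$
where $n=p+q+1=\dim C$ and $N=n+k$. We always assume that $C$ is area minimizing. This means that $n\ge8$, or that $n=7$ and $\{p,q\}\neq\{1,5\}$ (see \cite{BDG,La,HS}). We write $X=(x,y)\in\R^{n+1}\times\R^k$ and $r=|x|$. The Jacobi operator of $\Cb$ is
\begin{equation}\label{def:L}
L=\Delta_\Cb+\frac{n-1}{r^2},\qquad Lr^{-\gamma}=0,\qquad \gamma=\frac12\Big(n-2-\sqrt{n^2-8n+8}\Big)\in(1,2].
\end{equation}

Simon \cite{S93} proved the uniqueness of certain cylindrical tangent cones when the singular set of $M$ has no gaps along the axis. Without this assumption, the results that we know for $\Cb$ concern $k=1$. The case $n\geq8$ is due to Simon \cite{S94}. When $n=7$ one has $\gamma=2$, and every homogeneous cubic $P$ on $\R^k$ gives a Jacobi field of degree one,
\begin{equation}\label{def:uP}
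u_P=\frac{P(y)}{r^2}-\frac{\Delta P(y)}{6},
\end{equation}
which is not a rotation. For area minimizing $M$, Sz\'ekelyhidi \cite{Sz1} proved the uniqueness of $C_{3,3}\times\R$, and Firester, Tsiamis and Wang \cite{FTW} that of $C_{2,4}\times\R$. Their proofs smooth out the link of $\Cb$ in the direction $u_P$. This is possible because $P=y^3$ does not vanish at the two singular points of the link, whereas for $k\ge2$ every cubic vanishes somewhere on $\Sb^{k-1}$. As far as we know, three questions have remained open for $n=7$: uniqueness for $k\ge2$, the true rate of convergence, and the existence of a hypersurface for which this rate is not polynomial. The examples of \cite{Sz2} converge polynomially.

We answer these three questions. To state the results, recall from Hardt and Simon \cite{HS} that the two sides of $C$ contain smooth minimal hypersurfaces $H_{\pm1}$, asymptotic to the graphs of $\pm r^{-\gamma}$ over $C$, and that the leaves
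$$H_t=|t|^{\frac1{1+\gamma}}H_{\operatorname{sign}t},\qquad H_0=C,$$
foliate $\R^{n+1}$. Let $T(x)=t$ for $x\in H_t$. We measure the distance to $\Cb$ by
$$D(M)=\sup\big\{|T(x)|:\ (x,y)\in M\cap B_1\big\}.$$
When $n=7$, $H_{\pm1}$ is at infinity the graph of
\begin{equation}\label{eq:tail}
\pm\Big(\frac1{r^2}-\frac{b_\pm}{r^3}+O\Big(\frac1{r^5}\Big)\Big),\qquad\text{and}\qquad b:=\frac{b_++b_-}{2}>0
\end{equation}
(see Lemma \ref{lem:tail}). Let $\Sigma$ be the link of $C$. On homogeneous cubics we define
\begin{equation}\label{def:Phi}
\langle P,Q\rangle=\int_{\Cb\cap\partial B_1}u_Pu_Q,\qquad \Phi(P)=\frac{3b|\Sigma|}{7N}\int_{\Sb^{k-1}}|P(y)|^{\frac73},
\end{equation}
and we write $|P|$ and $\nabla\Phi$ for the norm and the gradient given by this scalar product. Our main result is the following.

\begin{theorem}[Uniqueness of the tangent cone and rate of convergence]\label{thm:1}
Let $C$ be an area minimizing quadratic cone and $k\ge1$. Let $M$ be a stationary integral varifold in a smooth Riemannian manifold of dimension $N+1$. Assume that $\Cb$, with multiplicity one, is a tangent cone of $M$ at $0$. Then it is the only one. Moreover, one of the following holds as $s\to+\infty$.

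\smallskip
\noindent$(i)$ (Polynomial regime) $D(M_s)=O(e^{-\beta s})$, where $\beta=\beta(\Cb)>0$.

\smallskip
\noindent$(ii)$ (Logarithmic regime) $n=7$, and there are homogeneous cubics $P_s$ such that
\begin{equation}\label{eq:expansion}
T(x)=P_s(y)-\frac{r^2}{6}\Delta P_s(y)+o(s^{-3})\quad\text{uniformly on }M_s\cap B_1,
\end{equation}
\begin{equation}\label{eq:law}
P_{s+1}-P_s=-\nabla\Phi(P_s)+o(s^{-4}),\qquad K^{-1}\le s^3|P_s|\le K,
\end{equation}
where $K=K(\Cb)$. If $k=1$, then $0$ is an isolated singular point of $M$. In this case, after possibly changing $y$ to $-y$,
\begin{equation}\label{eq:rate}
\frac{M-(0,y)}{\lambda(y)}\to H_{\pm1}\times\R\quad\text{as }y\to0^\pm,\qquad \lambda(y)=\frac{3\pi}{8b}\,\frac{|y|}{|\log|y||}.
\end{equation}
\end{theorem}

\begin{theorem}[Existence of the logarithmic regime]\label{thm:2}
Let $C=C_{3,3}$ or $C_{2,4}$. There is an area minimizing boundary in a ball of $\R^9$ which has the tangent cone $C\times\R$ at $0$ and satisfies $(ii)$.
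\end{theorem}

\begin{theorem}[Tangent cones at infinity]\label{thm:3}
Let $M$ be a stationary integral varifold in $\R^{N+1}$. If $\Cb$, with multiplicity one, is a tangent cone of $M$ at infinity, then it is the only one, and $D(M_s)=O(e^{-\beta|s|})$ as $s\to-\infty$.
\end{theorem}

\begin{remark}
In the regime $(ii)$, the Hausdorff distance between $\rho^{-1}M$ and $\Cb$ in the unit ball is of order $|\log\rho|^{-1}$. Away from the axis it is of order $|\log\rho|^{-3}$. Multiplying the example of Theorem \ref{thm:2} by $\R^{k-1}$ shows that this regime occurs for every $k$. We do not know whether $s^3P_s$ always converges when $k\ge2$.
\end{remark}

\begin{remark}
The proof is modeled on the work of Ghoul \cite{G} on the corotational harmonic map heat flow from $\R^7$ to $\Sb^7$. The linearization of that flow at the equator map is also $\Delta+6/r^2$ in dimension 7, and the stationary solution has the tail $\frac\pi2-a_0r^{-2}+a_1r^{-3}$. The mode which carries the scale is neutral in self-similar variables, so the leading term of the tail gives no law for it. The idea of \cite{G} is to obtain this law from the next coefficient $a_1>0$. It leads to the blowup speed
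$$\lambda(t)\sim\frac{\sqrt{t_*-t}}{|\log(t_*-t)|},$$
which had been predicted by Biernat \cite{B}. In our problem, the distance to the singular point plays the role of $\sqrt{t_*-t}$, and $b$ plays the role of $a_1$.
\end{remark}

\begin{remark}
Several other ingredients come from earlier work. For $k=1$, Sz\'ekelyhidi \cite{Sz1} found that the $r^{-3}$ term in \eqref{eq:tail} obstructs $u_P$ at the order $|P|^{4/3}$, and used this to get an inequality of \L ojasiewicz type. The tail is studied in \cite{Sz1,FTW}. The use of the leaves $H_t$ to measure the distance to $\Cb$ is taken from \cite{Sz1,Sz2,ES}. Proposition \ref{prop:profile} is a version of the non-concentration estimates of these papers, which we prove without nonlinear barriers. Lemma \ref{lem:three} is a three annulus lemma in the manner of Simon \cite{S85}. The topological argument of Section \ref{sec:5} goes back to \cite{BK,MZ}.
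\end{remark}

\noindent - \textbf{Notation.} We identify a varifold with its support when we speak of its points. The axis is the set $\{r=0\}$. We write $f\lesssim g$ for $f\le Kg$, and $f\simeq g$ for $f\lesssim g\lesssim f$. The function
$$d(x)=\frac{p|x''|^2-q|x'|^2}{2\sqrt{pq}\,|x|}$$
is Lipschitz and vanishes on $C$, and $\nabla d$ is a unit normal to $C$. Graphs over $\Cb$ are taken along this normal. We set
$$\Ec(M)=\min_{O\in O(N+1)}D(OM),$$
and note that
\begin{equation}\label{eq:scal}
D(e^\tau M)\le e^{(1+\gamma)\tau}D(M),\qquad \Ec(e^\tau M)\le e^{(1+\gamma)\tau}\Ec(M)\qquad\text{for }\tau\ge0 .
\end{equation}
The orthogonal maps which preserve $\Cb$ also preserve $|T|$ and $|d|$. Let $\mathfrak m$ be a complement of their Lie algebra in $\mathfrak{so}(N+1)$. For $A\in\mathfrak m$ we set $\phi_A(X)=AX\cdot\nabla d$. For a function $u$ on $\Cb$ we write
$$u_\theta=\theta^{-1}u(\theta\,\cdot),\qquad \|u\|=\sup_{\Cb\cap B_1}r^\gamma|u|,\qquad [u]=\min_{A\in\mathfrak m}\|u-\phi_A\|.$$

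\medskip
\noindent - \textbf{Strategy of the proof.} Let $n=7$, and let $D(M)=\delta=\lambda^3$ be small.

\smallskip
\noindent$(i)$ \textit{Inner and outer profiles.} For $r\gg\lambda$, $M$ is the graph of a function close to $\delta u$, where $Lu=0$. The function $v=r^2u$ has a trace on the axis. The strong maximum principle shows that, at the scale $\lambda$, the slice of $M$ at height $y$ is close to the leaf $H_{\delta v(0,y)}$. This is also true where the trace vanishes, and we need no finer description of $M$ there.

\smallskip
\noindent$(ii)$ \textit{The second term of the tail.} We cut off the graph function at $r\simeq\lambda$. It then solves the Jacobi equation with a source concentrated near the axis. The term $r^{-2}$ of \eqref{eq:tail} contributes nothing to this source. The term $r^{-3}$ contributes $\delta^{4/3}b_\pm|v|^{1/3}v$.

\smallskip
\noindent$(iii)$ \textit{Modulation equations.} We project on the Jacobi fields of degree one. At the order $\delta^{4/3}$ the rotations do not move, and the cubic obeys $\dot P=-\nabla\Phi(P)$. Since $\Phi$ is positive and homogeneous of degree $7/3$, this gives $|P|\simeq s^{-3}$ and the convergence of the rotations.

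\smallskip
\noindent$(iv)$ \textit{Control of the unstable modes.} For Theorem \ref{thm:2} we solve a Plateau problem with three parameters, one for each growing mode. The minimizer may not be unique. We show that all minimizers with the same boundary leave the neutral regime in almost the same direction, which is enough to apply Brouwer's theorem.

\medskip
Section \ref{sec:2} describes the inner and outer profiles, and Section \ref{sec:3} derives the modulation equations. Theorems \ref{thm:1} and \ref{thm:3} are proved in Section \ref{sec:4}, and Theorem \ref{thm:2} in Section \ref{sec:5}. The sign of $b$ is checked in Appendix \ref{ap:A}.

\section{Structure of the blow-up profile.}\label{sec:2}

In this section we describe, to first order, a minimal hypersurface close to $\Cb$. We begin with the foliation and the linearized operator.

\subsection{The Hardt--Simon foliation.}
The area minimizing quadratic cones are strictly minimizing (see \cite{HS,ESp}). By \cite{HS}, this gives the decay $r^{-\gamma}$ of $H_{\pm1}$ stated in the introduction. Also, $H_{\pm1}$ meets each ray on its side of $C$ once and transversally. Hence $|x\cdot\nu|$, where $\nu$ is the unit normal, is a positive Jacobi field on $H_{\pm1}$, comparable to $r^{-\gamma}$. The function $T$ is continuous and homogeneous of degree $1+\gamma$, and
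\begin{equation}\label{eq:Td}
|T|\simeq r^\gamma|d|,\qquad \frac{T}{r^\gamma d}\to1\quad\text{as }\frac dr\to0 .
\end{equation}

\begin{lemma}[Second term of the tail]\label{lem:tail}
For $C=C_{3,3}$ and $C=C_{2,4}$, the expansion \eqref{eq:tail} holds and can be differentiated, and $b_++b_->0$.
\end{lemma}

The proof is given in Appendix \ref{ap:A}. By scaling, for $n=7$ the leaf $H_t$ is at infinity the graph of
\begin{equation}\label{eq:ht}
h_t=t\,r^{-2}-\Bc(t)\,r^{-3}+O(r^{-5}),\qquad \Bc(t)=b_{\operatorname{sign}t}\,|t|^{\frac13}t .
\end{equation}

We shall use the following form of the strong maximum principle.

\begin{lemma}[Comparison with the leaves]\label{lem:max}
If a stationary integral varifold in $\R^{N+1}$ lies on one side of $H_t\times\R^k$ and touches it, then it contains $H_t\times\R^k$.
\end{lemma}

\begin{proof}
The regular part of $H_t\times\R^k$ is connected. If it is touched, the claim is the theorem of Solomon and White \cite{SW}. Otherwise $t=0$, and the contact set lies in the axis, whose dimension is less than $N-2$. This is excluded by the theorem of Ilmanen \cite{I}: two stationary integral $N$-varifolds in $\R^{N+1}$ whose supports meet in a set of zero $\mathcal H^{N-2}$ measure have disjoint supports.
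\end{proof}

\subsection{Admissible Jacobi fields.}

\begin{definition}[Admissible field]
A function $u$ on the regular part of $\Cb\cap B_R$ is admissible if $Lu=0$ and $r^\gamma u$ is bounded.
\end{definition}

The eigenvalues of $-\Delta_\Sigma$ are
$$\mu_{ij}=(n-1)\Big(\frac{i(i+p-1)}{p}+\frac{j(j+q-1)}{q}\Big),\qquad i,j\ge0 .$$
Let $a_{ij}$ be the larger root of $a(a+n-2)=\mu_{ij}-(n-1)$. Then $a_{00}=-\gamma$, $a_{10}=a_{01}=0$, $a_{11}=1$, and all the other $a_{ij}$ exceed $1$. We recall the following result, obtained by separation of variables (see \cite{S94,S21,ES}).

\begin{lemma}[Expansion of admissible fields]\label{lem:jac}
$(i)$ The homogeneous admissible fields are finite sums of terms $r^{a}\varphi(x/r)h(r,y)$. Here $a=a_{ij}$, $\varphi$ is an eigenfunction for $\mu_{ij}$, and $h$ is a homogeneous polynomial, even in $r$, which solves
$$h_{rr}+\frac{n-1+2a}{r}h_r+\Delta_yh=0 .$$
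Such an $h$ is determined by the polynomial $h(0,\cdot)$, which is arbitrary.

\noindent$(ii)$ An admissible field $u$ on $\Cb\cap B_1$ is the sum in $L^2$ of homogeneous admissible fields. Those of different degrees are orthogonal on each sphere $\Cb\cap\partial B_\rho$. Moreover,
$$\sup_{\Cb\cap B_{1/2}}r^\gamma|u|\lesssim\|u\|_{L^2(\Cb\cap B_1)}.$$
\end{lemma}

We record three consequences. First, if $u_+$ is the sum of the components of $u$ of degree at least $\sigma$, then
\begin{equation}\label{eq:rem}
\|(u_+)_\theta\|\lesssim\theta^{\sigma-1}\|u\|\qquad\text{for }\theta\le\tfrac12 .
\end{equation}
Second, the two lowest degrees are $-\gamma$ and $1-\gamma$. Applying \eqref{eq:rem} with $\sigma=1-\gamma$ around each point of the axis, we see that $v=r^\gamma u$ extends continuously to the axis, with a local modulus of continuity controlled by $\|u\|$. Third, the space of admissible fields of degree one is
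$$\Kc=\{\phi_A:A\in\mathfrak m\}\quad\text{if }n\ge8,\qquad \Kc=\{\phi_A\}\oplus\{u_P: P\text{ homogeneous cubic}\}\quad\text{if }n=7 .$$
Indeed, the terms of degree one with $a\in\{0,1\}$ are the rotations, and $1+\gamma$ is an integer only when $n=7$. The sum is orthogonal in $L^2(\Cb\cap\partial B_1)$. We fix $\alpha\in(0,1]$ such that $1$ is the only degree in $(1-\alpha,1+\alpha)$.

\subsection{Inner and outer profiles.}

\begin{definition}[Flat sequence]
Let $0<\delta_j\to0$. A sequence $M_j$ is $\delta_j$-flat in $B_R$ if
\begin{itemize}
\item $M_j$ is a stationary integral varifold for a metric $g_j$ with $\|g_j-g_{\rm eucl}\|_{C^5(B_R)}\lesssim\delta_j^2$;
\item $M_j\to\Cb$ in $B_R$ as varifolds, with multiplicity one;
\item $|T|\lesssim\delta_j$ on $M_j\cap B_R$.
\end{itemize}
We then set $\lambda_j=\delta_j^{1/(1+\gamma)}$.
\end{definition}

\begin{proposition}[Description of flat sequences]\label{prop:profile}
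Let $M_j$ be $\delta_j$-flat in $B_R$. Along a subsequence, there is an admissible field $u=r^{-\gamma}v$ on $\Cb\cap B_R$, called the limit of the sequence, such that the following hold in each smaller ball $B_{R'}$.

\noindent$(i)$ (Outer profile) For some $R_0\ge1$, $M_j$ is in $\{r\ge R_0\lambda_j\}$ the graph of a function $u_j$, and $u_j/\delta_j\to u$. Let $\chi$ be smooth, equal to $0$ on $[0,R_0]$ and to $1$ on $[2R_0,\infty)$. Set $\tilde u_j=\chi(r/\lambda_j)u_j$ and $f_j=L\tilde u_j$. Then
\begin{equation}\label{eq:ufbound}
|\nabla^i\tilde u_j|\lesssim\delta_jr^{-\gamma-i}\quad(i\le3),\qquad |f_j|\lesssim\delta_j^2\,r^{-2\gamma-3}\,\mathbf 1_{\{r\ge\lambda_j\}} .
\end{equation}

\noindent$(ii)$ (Inner profile) If $y_j\to y$, then $\lambda_j^{-1}(M_j-(0,y_j))\to H_{v(0,y)}\times\R^k$ with multiplicity one, and in $C^3$ near the regular points of the limit.

\noindent$(iii)$ (Uniform convergence) If $X_j\in M_j$ and $X_j\to X$, then $T(X_j)/\delta_j\to v(X)$.
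\end{proposition}

\begin{proof}
By monotonicity, the mass ratios of $M_j$ are locally bounded, so all the rescalings below have convergent subsequences.

\smallskip
\noindent\textbf{Step 1: The graphical region.} Let $|y_j|\le R'$ and $\lambda_j\ll r_j\ll1$. Any limit of $r_j^{-1}(M_j-(0,y_j))$ is supported in $\Cb$. By the constancy theorem it is an integer multiple of $\Cb$. Consider a smoothed mass ratio of $M_j$ at $(0,y_j)$, as a function of the radius. It is continuous. It is close to that of $\Cb$ at a fixed small radius, and close to an integer multiple of that of $\Cb$ at all radii down to $r_j$. Hence the multiple is one.

Allard's theorem \cite{Al} now shows that $M_j$ is a graph in $\{r\geq R_0\lambda_j\}$ for $R_0$ and $j$ large. The bounds on $\tilde u_j$ follow from \eqref{eq:Td} and the Schauder estimates. The minimal surface equation gives
$$|Lu_j|\lesssim\frac1r\Big(\frac{|u_j|}r+|\nabla u_j|+r|\nabla^2u_j|\Big)^2+\frac{\delta_j^2}{r}\lesssim\delta_j^2r^{-2\gamma-3},$$
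where the term $\delta_j^2/r$ comes from the metric. The terms with derivatives of $\chi$ are $O(\delta_jr^{-\gamma-2})$ and are supported where $r\simeq\lambda_j$. They obey the same bound, which proves \eqref{eq:ufbound}.

\smallskip
\noindent\textbf{Step 2: Convergence in the intermediate region.} Since $n-2-2\gamma\ge1$, we have $Lr^{-\gamma-1/2}\le-\frac14r^{-\gamma-5/2}$. By \eqref{eq:ufbound}, a fixed multiple $W_j$ of
$$\delta_jr^{-\gamma}\min\big\{1,(\lambda_j/r)^{1/2}\big\}$$
therefore satisfies $LW_j\le-|f_j|$ weakly. We solve $Lw_j=f_j$ on $\Cb\cap B_{R'}\cap\{r>\sigma\}$ with zero boundary values, and let $\sigma\to0$. This gives a solution with $|w_j|\le W_j$.

The fields $(\tilde u_j-w_j)/\delta_j$ are admissible, with a uniform bound. After multiplication by $r^\gamma$, a subsequence converges locally uniformly, up to the axis, to some $v=r^\gamma u$. Since $W_j/\delta_j\to0$ away from the axis, $u_j/\delta_j\to u$, and a diagonal argument defines $u$ in $B_R$. This proves $(i)$. Using \eqref{eq:Td}, we also get, on the graph,
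\begin{equation}\label{eq:inter}
\Big|\frac T{\delta_j}-v\Big|\le\omega\Big(\frac r{\lambda_j}\Big)+o(1),\qquad\text{where }\omega(\varrho)\to0\text{ as }\varrho\to\infty .
\end{equation}

\smallskip
\noindent\textbf{Step 3: The core.} Let $\hat M$ be a limit of $\lambda_j^{-1}(M_j-(0,y_j))$, and let $t=v(0,y)$. On $\hat M$ the function $T$ is bounded. By \eqref{eq:inter}, $T\to t$ on $\hat M$ as $r\to\infty$, uniformly in the $\R^k$ variable.

Suppose that $t^*=\sup_{\hat M}T>t$. Along a maximizing sequence $r$ stays bounded. Translating in $\R^k$ and passing to the limit, we find a stationary integral varifold which touches $H_{t^*}\times\R^k$ from one side, and on which $T\to t$ as $r\to\infty$. This contradicts Lemma \ref{lem:max}. The infimum is treated in the same way, so $\hat M$ is supported in $H_t\times\R^k$.

By the constancy theorem and Step 1, $\hat M=H_t\times\R^k$ with multiplicity one. Allard's theorem completes the proof of $(ii)$. Finally, $(iii)$ follows from $(ii)$ if $r(X_j)/\lambda_j$ is bounded, and from \eqref{eq:inter} if it tends to infinity.
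\end{proof}

\begin{lemma}[Action of rotations]\label{lem:rot}
Let $M_j$ be $\delta_j$-flat in $B_R$, with limit $u$.

\noindent$(i)$ If $A_j/\delta_j\to A$ in $\mathfrak m$, then $e^{-A_j}M_j$ is $\delta_j$-flat in $B_R$, with limit $u-\phi_A$. Its graph function is $u_j-\phi_{A_j}+O(\delta_j^2r^{-\gamma-1})$.

\noindent$(ii)$ If $O_j\in O(N+1)$ and $|T|\lesssim\delta_j$ on $O_jM_j$ in a fixed ball around $0$, then $O_j=S_je^{-A_j}$, with $S_j\Cb=\Cb$, $A_j\in\mathfrak m$ and $|A_j|\lesssim\delta_j$.

\noindent$(iii)$ For $0<\theta<R$, we have $D(\theta^{-1}M_j)/\delta_j\to\|u_\theta\|$ and $\Ec(\theta^{-1}M_j)/\delta_j\to[u_\theta]$.
\end{lemma}

\begin{proof}
$(i)$ The bound on $T$ is preserved because $r^\gamma d$ is locally Lipschitz and comparable to $T$. The points of the graph move by $O(\delta_j)$, which is $o(r)$. Taylor's formula and \eqref{eq:ufbound} give the new graph function.

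$(ii)$ On a fixed open piece of the regular part of $\Cb$ we have $d\circ O_j=O(\delta_j)$. By analyticity, every limit of $O_j$ preserves $\Cb$. Hence $O_j=S_je^{-A_j}$ with $A_j\to0$. On the same piece, $d\circ e^{-A_j}=-\phi_{A_j}+O(|A_j|^2)$. Since $A\mapsto\phi_A$ is injective on $\mathfrak m$, we get $|A_j|\lesssim\delta_j$.

$(iii)$ The first limit follows from Proposition \ref{prop:profile}. The second follows from the first, because by $(ii)$ it is enough to minimize over the rotations considered in $(i)$.
\end{proof}

\section{Modulation equations.}\label{sec:3}

Throughout this section $n=7$. We define the component of $M$ on $\Kc$, and we compute its variation from one scale to the next.

Let $\eta$ be smooth and nonincreasing, with $\eta=1$ on $[0,\frac14]$ and $\eta=0$ on $[\frac12,\infty)$. With $\rho=|X|$, set
$$\zeta(\rho)=\eta(\rho)-\eta(e\rho),\qquad \varpi(\rho)=\frac{1}{N\rho^N}\Big(\eta''-\frac{N-1}{\rho}\eta'\Big).$$
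For $\phi\in\Kc$, the Kelvin transform $\phi^*=\rho^{-N}\phi$ is a Jacobi field. A direct computation gives
\begin{equation}\label{eq:dual}
L(\eta\phi^*)=N\varpi\phi,\qquad \int_0^\infty\varpi\,\rho^{N+1}d\rho=1,\qquad\int_0^\infty\zeta\,\frac{d\rho}\rho=1 .
\end{equation}
The formulas for $u_P$ and $\phi_A$ make sense at all points of $\R^{N+1}$ off the axis. We can thus define $\Pi(M)=u_{P(M)}+\phi_{A(M)}\in\Kc$ by
$$\langle\Pi(M),\phi\rangle=\int d(x)\,\phi(X)\,\varpi(|X|)\,d\mu_M\qquad\text{for all }\phi\in\Kc .$$
Here the scalar product is that of $L^2(\Cb\cap\partial B_1)$, and $\mu_M$ is the Euclidean mass measure.

\begin{proposition}[Modulation equations]\label{prop:mod}
Let $M_j$ be $\delta_j$-flat in $B_1$, with limit $u=r^{-2}v$. Let $u^{(1)}$ be the component of $u$ of degree one. Then
\begin{equation}\label{eq:mod1}
\Pi(M_j)=\delta_j\big(u^{(1)}+o(1)\big),\qquad \Pi(e^{-A_j}M_j)=\Pi(M_j)-\phi_{A_j}+O(\delta_j^{3/2})\quad\text{if }|A_j|\lesssim\delta_j .
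\end{equation}
For $\phi=u_Q+\phi_A\in\Kc$, we have
\begin{equation}\label{eq:mod2}
\frac{\langle\Pi(eM_j)-\Pi(M_j),\phi\rangle}{\delta_j^{4/3}}\to-\frac{|\Sigma|}{N}\int_{\R^k}\Bc(v(0,y))\,Q(y)\,\frac{\zeta(|y|)}{|y|^N}\,dy .
\end{equation}
In particular, if $u\in\Kc$ and $P=v(0,\cdot)$, then
\begin{equation}\label{eq:mod3}
P(eM_j)-P(M_j)=-\delta_j^{4/3}\big(\nabla\Phi(P)+o(1)\big),\qquad A(eM_j)-A(M_j)=o(\delta_j^{4/3}).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: Reduction to the graph.} By monotonicity, the mass of $M_j\cap B_{1/2}\cap\{r\le\sigma\}$ is $O(\sigma^7)$. Since $|d(x)\phi(X)|\lesssim1/r$, the region $r\lesssim\lambda_j$ contributes $O(\lambda_j^6)=O(\delta_j^2)$ to $\Pi(M_j)$. On the graph, we replace $d$ by $u_j$, the area element by that of $\Cb$, and $\phi\varpi$ by its value at the base point. By \eqref{eq:ufbound}, this changes the integrand by $O(\delta_j^2r^{-7})$. Hence
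\begin{equation}\label{eq:Pigraph}
\langle\Pi(M_j),\phi\rangle=\int_\Cb\tilde u_j\,\phi\,\varpi+O(\delta_j^2|\log\delta_j|).
\end{equation}
The first formula of \eqref{eq:mod1} follows by dominated convergence, orthogonality and \eqref{eq:dual}. The second follows from \eqref{eq:Pigraph} and Lemma \ref{lem:rot}$(i)$.

\smallskip
\noindent\textbf{Step 2: Green's identity.} We apply \eqref{eq:Pigraph} to $eM_j$, with the function $e\tilde u_j(\cdot/e)$, and change variables. By \eqref{eq:dual},
$$\langle\Pi(eM_j)-\Pi(M_j),\phi\rangle=-\frac1N\int_\Cb\tilde u_j\,L(\zeta\phi^*)+O(\delta_j^{3/2})=-\frac1N\int_\Cb f_j\,\zeta\phi^*+O(\delta_j^{3/2}).$$
There is no boundary term, since $\tilde u_j$ vanishes near the axis and $\zeta$ has compact support.

\smallskip
\noindent\textbf{Step 3: Contribution of the tail.} The function $g=r^2\zeta\phi^*$ is bounded and continuous, and $g(0,y)=\zeta(|y|)|y|^{-N}Q(y)$. Set $\hat f_j(\xi,y)=\lambda_jf_j(\lambda_j\xi,y)$ for $\xi\in C$. Then
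$$\int_\Cb f_j\,\zeta\phi^*=\lambda_j^4\int_{\R^k}\int_C\hat f_j(\xi,y)\,|\xi|^{-2}g(\lambda_j\xi,y)\,d\xi\,dy,\qquad\lambda_j^4=\delta_j^{4/3}.$$
By \eqref{eq:ufbound}, $|\hat f_j||\xi|^{-2}\lesssim|\xi|^{-9}\mathbf 1_{\{|\xi|\ge1\}}$, which is integrable on $C$. By Proposition \ref{prop:profile}$(ii)$, $\hat f_j(\cdot,y)\to L(\chi h_t)$ pointwise, where $t=v(0,y)$. From \eqref{eq:ht} we compute
$$\int_CL(\chi h_t)\,r^{-2}=|\Sigma|\lim_{r\to\infty}\big(r^4h_t'+2r^3h_t\big)=|\Sigma|\,\Bc(t).$$
Dominated convergence gives \eqref{eq:mod2}.

If $v(0,\cdot)=P$ is a homogeneous cubic, then $\Bc(P)Q|y|^{-N}$ is homogeneous of degree $-k$. By \eqref{eq:dual}, the integral in \eqref{eq:mod2} is $\int_{\Sb^{k-1}}\Bc(P)Q$. Since $P$ and $Q$ are odd, this equals $b\int_{\Sb^{k-1}}|P|^{1/3}PQ$. In view of \eqref{def:Phi}, we obtain \eqref{eq:mod3}.
\end{proof}

\section{Control of the scales and proof of Theorems \ref{thm:1} and \ref{thm:3}.}\label{sec:4}

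We first show that $\Cb$ is isolated up to rotations. We then separate the polynomial regime from the neutral one, and integrate the modulation equations in the latter.

\subsection{Rigidity of the cone.}

\begin{lemma}[Isolation of $\Cb$]\label{lem:isol}
Every stationary integral cone close enough to $\Cb$ as a varifold is a rotation of $\Cb$.
\end{lemma}

\begin{proof}
Suppose that cones $M_j\to\Cb$ are not rotations of $\Cb$. Then $\delta_j=\Ec(M_j)$ tends to $0$, and it is positive by the constancy theorem. After a rotation, $D(M_j)=\delta_j$. The sequence is $\delta_j$-flat in every ball. Its limit $u$ has degree one, and $[u]=1$ by Lemma \ref{lem:rot}. Hence $n=7$ and $u=u_P+\phi_A$ with $P\neq0$. Since $eM_j=M_j$, \eqref{eq:mod3} gives $\nabla\Phi(P)=0$. This is impossible, because $\langle\nabla\Phi(P),P\rangle=\frac73\Phi(P)>0$.
\end{proof}

\subsection{Growth and decay.}

\begin{lemma}[Three annulus lemma]\label{lem:three}
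For $\ell$ large, the following holds with $\Lambda=e^{\alpha\ell/2}$. Let $M_j$ be $\delta_j$-flat in $B_1$, and let $\eps_j\ge0$ satisfy $D(M_j)+\eps_j\le\delta_j$. Set
$$\delta_j^{(m)}=\Ec(e^{m\ell}M_j)+\eps_je^{-m\ell},\qquad m=1,2 .$$
Then, for $j$ large and for each choice of the sign,
$$\delta_j^{(1)}\ge\Lambda^{\pm1}\delta_j\quad\Longrightarrow\quad\delta_j^{(2)}\ge\Lambda^{\pm1}\delta_j^{(1)} .$$
The same is true with $D$ in place of $\Ec$.
\end{lemma}

\begin{proof}
Let $\theta=e^{-\ell}$. Along a subsequence, $M_j$ has a limit $u$ with $\|u\|\le1$. Write $u=u_-+u^{(1)}+u_+$, according to whether the degree is less than, equal to or greater than one. By Lemma \ref{lem:rot}, \eqref{eq:rem} and the equivalence of norms in finite dimension, $\delta_j^{(m)}/\delta_j$ converges along a subsequence to
$$E_m=F_m+O(\theta^{m\alpha}),\qquad F_m\simeq\|(u_-)_{\theta^m}\|+[u^{(1)}].$$
Moreover $[u^{(1)}]\lesssim1$ and $\|(u_-)_{\theta^2}\|\gtrsim\theta^{-\alpha}\|(u_-)_\theta\|$. None of these constants depends on $\theta$.

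Take $\theta$ small. If $E_1\ge\theta^{-\alpha/2}$, then $E_1\simeq\|(u_-)_\theta\|$, and so $E_2\gtrsim\theta^{-\alpha}E_1$. If $E_1\ge\theta^{\alpha/2}$, then $E_1\simeq F_1$, and so $E_2\gtrsim E_1$. In both cases the required inequality is strict in the limit, which proves the claim. The proof for $D$ is the same.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}.}
The set of tangent cones at $0$ is connected. By Lemma \ref{lem:isol}, they are all rotations of $\Cb$. Hence
$$\delta(s):=\Ec(M_s)+e^{-s}\to0 .$$
On bounded sets, the metric of $M_s$ differs from the Euclidean one by $O(e^{-2s})$. So if $s_j\to\infty$ and $D(O_jM_{s_j})\lesssim\delta(s_j)$, the sequence $O_jM_{s_j}$ is $\delta(s_j)$-flat in $B_1$. Statements about flat sequences therefore hold for all large $s$, by contradiction.

Let $\tau_i=\delta((i+1)\ell)/\delta(i\ell)$. By Lemma \ref{lem:three}, for large $i$, each of the inequalities $\tau_i\ge\Lambda$ and $\tau_i\ge\Lambda^{-1}$ passes from $i$ to $i+1$. Since $\delta\to0$, the first one fails for all large $i$. Two cases remain.

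\smallskip
\noindent\textbf{Step 1: The polynomial regime.} Suppose that $\tau_i<\Lambda^{-1}$ for all large $i$. Then $\delta(s)\lesssim e^{-\alpha s/2}$. By Lemma \ref{lem:rot}$(ii)$, we can choose rotations $O_i$ which realize $\Ec(M_{i\ell})$ and satisfy $|O_{i+1}-O_i|\lesssim\delta(i\ell)$. They converge to some $O_\infty$, and \eqref{eq:scal} and \eqref{eq:Td} give $D(O_\infty M_s)\lesssim e^{-\alpha s/2}$. Since $\Cb$ is a tangent cone, $O_\infty$ preserves $\Cb$. This proves uniqueness and $(i)$, with $\beta=\alpha/2$.

\smallskip
\noindent\textbf{Step 2: Identification of the neutral mode.} Suppose now that $\Lambda^{-1}\le\tau_i<\Lambda$ for all large $i$. By \eqref{eq:scal},
\begin{equation}\label{eq:slow}
\delta(s')\lesssim e^{\alpha|s'-s|/2}\delta(s)\qquad\text{for all large }s,s' .
\end{equation}
In particular $e^{-s}=o(\delta(s))$.

Let $s_j\to\infty$ and $D(O_jM_{s_j})\lesssim\delta(s_j)$. Fix $R>1$, and compare $O_j$ with the rotation which realizes $\Ec(R^{-1}M_{s_j})$. By \eqref{eq:slow} and Lemma \ref{lem:rot}, $O_jM_{s_j}$ is $\delta(s_j)$-flat in $B_R$. Its limit $u$ is thus defined on all of $\Cb$, and
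$$[u]=1,\qquad[u_\theta]\lesssim\max\{\theta,\theta^{-1}\}^{\alpha/2}\quad\text{for all }\theta>0 .$$
Each component of $u_\theta$ of degree different from one is controlled by $[u_\theta]$. By the choice of $\alpha$, these components vanish. Therefore
\begin{equation}\label{eq:neutral}
n=7,\qquad u=u_P+\phi_A,\qquad[u_P]=1 .
\end{equation}

\smallskip
\noindent\textbf{Step 3: Choice of the rotations.} Fix $K_0$ such that $\|u_P\|\le K_0[u_P]$ for all homogeneous cubics. We say that $O$ is adapted at time $s$ if
$$D(OM_s)\le2K_0\,\delta(s),\qquad|A(OM_s)|\le\delta(s)^{7/5}.$$
By \eqref{eq:neutral}, \eqref{eq:mod1} and Lemma \ref{lem:rot}, the following holds for each fixed $K$ and large $s$: if $D(OM_s)\le K\delta(s)$, then $e^{-A(OM_s)}O$ is adapted at time $s$.

We start from a rotation adapted at a large integer time, and we define
$$O_{i+1}=e^{-A(O_iM_{i+1})}O_i,\qquad P_i=P(O_iM_i).$$
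If $O_i$ is adapted at time $i$, then $D(O_iM_{i+1})\lesssim\delta(i+1)$ by \eqref{eq:scal} and \eqref{eq:slow}. Hence $O_{i+1}$ is adapted at time $i+1$. By \eqref{eq:neutral} and \eqref{eq:mod1}, $|P_i|\simeq\delta(i)$. Since $7/5>4/3$, \eqref{eq:mod1} and \eqref{eq:mod3} yield
\begin{equation}\label{eq:discrete}
P_{i+1}-P_i=-\nabla\Phi(P_i)+o(|P_i|^{4/3}),\qquad|O_{i+1}-O_i|=o(|P_i|^{4/3}).
\end{equation}

\smallskip
\noindent\textbf{Step 4: Integration.} From \eqref{eq:discrete} and the homogeneity of $\Phi$,
\begin{equation}\label{eq:incr}
|P_{i+1}|^{-\frac13}-|P_i|^{-\frac13}=\frac79\,\Phi\Big(\frac{P_i}{|P_i|}\Big)+o(1).
\end{equation}
On the unit sphere, $\Phi$ lies between two positive constants. Hence $|P_i|\simeq i^{-3}$ for large $i$, with constants that depend only on $\Cb$. It follows that $O_i$ has a limit $O_\infty$, and that $|O_i-O_\infty|=o(i^{-3})$. Thus $O_\infty M_s\to\Cb$. This proves uniqueness, and shows that $O_\infty$ preserves $\Cb$.

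By Lemma \ref{lem:rot}$(i)$, the sequences $O_\infty M_i$ and $O_iM_i$ have the same limits $u_P$, where $P=\lim P_i/\delta(i)$. Proposition \ref{prop:profile}$(iii)$ gives \eqref{eq:expansion} for $O_\infty M$, with $P_s=P_{\lfloor s\rfloor}$, and \eqref{eq:law} is \eqref{eq:discrete}. Removing $O_\infty$ only changes $P_s$ by a sign and an isometry of $\R^k$, under which $\Phi$ is invariant.

Finally, let $k=1$ and $P_s=c_sy^3$. The sign of $c_s$ is eventually constant, and we may take it positive. Setting $r=\sin\vartheta$ and $y=\cos\vartheta$ on the link of $\Cb$, we find
$$\langle y^3,y^3\rangle=|\Sigma|\int_0^\pi y^2(y^2-r^2)^2r^2\,d\vartheta=\frac{\pi|\Sigma|}{32}.$$
Since $N=8$, \eqref{eq:discrete} reads $c_{s+1}-c_s=-\big(\frac{8b}\pi+o(1)\big)c_s^{4/3}$. Hence $c_s^{1/3}\sim\frac{3\pi}{8bs}$. We apply Proposition \ref{prop:profile}$(ii)$ to $M_s$ at the points $(0,\pm1)$, with $s=|\log|y||$, and obtain \eqref{eq:rate}. As $y^3$ vanishes only at $0$, the same proposition shows that $M_s$ is smooth near $\partial B_1$ for large $s$. The singular point is therefore isolated, and Theorem \ref{thm:1} is proved. \qed

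\subsection{Proof of Theorem \ref{thm:3}.}
Set $\delta(s)=\Ec(M_s)$. By Lemma \ref{lem:isol}, $\delta(s)\to0$ as $s\to-\infty$. If $\delta$ vanishes along a sequence $s\to-\infty$, then $M=\Cb$. Otherwise we define $\tau_i$ as before. By Lemma \ref{lem:three}, for very negative $i$, each of the inequalities $\tau_i<\Lambda^{-1}$ and $\tau_i<\Lambda$ passes from $i$ to $i-1$. The first one is incompatible with $\delta\to0$.

Suppose that $\Lambda^{-1}\le\tau_i<\Lambda$ for all very negative $i$. Then Step 2 applies. The rotations of Step 3 can be defined for decreasing $i$, by $O_{i-1}=e^{-A(O_iM_{i-1})}O_i$. By \eqref{eq:incr} we get $|P_{i-1}|>|P_i|$, which contradicts $|P_i|\simeq\delta(i)\to0$.

Hence $\tau_i\ge\Lambda$ for all very negative $i$, and we conclude as in Step 1. \qed

\section{The trapped regime and proof of Theorem \ref{thm:2}.}\label{sec:5}

We now take $n=7$ and $k=1$, and we use \eqref{def:uP} for all polynomials $P$ of degree at most 3. We first prepare a family of boundary data. We then describe the minimizers until the growing modes become visible, and finally choose the data so that this never happens.

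\subsection{Preparation of the boundary data.}
We work in $\mathcal U=\{|x|<1\}\times\R/2\pi\mathbb Z$, whose boundary does not meet the axis. Let $G$ be the group generated by $O(p+1)\times O(q+1)$ and $y\mapsto\pi-y$. Let $\kappa>0$ be a small constant, to be fixed below. For $\rho_0\in(0,1)$ and $a=(a_0,a_1,a_2)$ with $|a|\le2\kappa$, set
$$v_a(0,y)=\sin^3y+\sum_{i=0}^2a_i\rho_0^{3-i}\sin^iy .$$
We define $v_a(r,y)$ by multiplying the $m$-th Fourier mode by $\sinh(mr)/(mr)$. Then $v_a$ is harmonic on $\R^3\times\R$, that is, $L(r^{-2}v_a)=0$.

For small $\eps>0$, we minimize the perimeter among the sets which agree with $\{d(x)<\eps|x|v_a(1,y)\}$ outside $\mathcal U$. Minimizers are stable under unions, so there is a largest one, and it is $G$-invariant. Let $\Mc(a)$ be the set of the boundaries in $\mathcal U$ of all $G$-invariant minimizers. By the compactness theorem for minimizers, the set of pairs $(a,M)$ with $M\in\Mc(a)$ is compact for varifold convergence.

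Since $\partial\mathcal U$ is strictly mean convex, $M$ reaches it only along $\{|x|=1,\ d=\eps v_a\}$. Comparison with the leaves gives $|T|\lesssim\eps$ on $M$. Let $\eps\to0$ with $\rho_0$ fixed. Then $M\to\Cb\cap\mathcal U$. By Allard's boundary theorem \cite{Al2} and the Schauder estimates, $M$ is near $\partial\mathcal U$ a smooth graph of size $O(\eps)$. In the interior we apply Proposition \ref{prop:profile}. The limit $v$ is bounded and harmonic on $\{0<r<1\}\subset\R^3\times\R/2\pi\mathbb Z$, and equals $v_a$ for $r=1$. Hence $v=v_a$.

We can therefore take $\rho_0=1/j$ and choose $\eps=\eps_j\to0$ such that
\begin{equation}\label{eq:init}
\sup_M\Big|\frac T{\eps_j}-v_a\Big|\le\rho_0^4\qquad\text{for all }a\text{ and all }M\in\Mc(a).
\end{equation}
From now on, all limits are taken as $j\to\infty$. They are uniform in $a$, $M$ and $s$, because we prove them along arbitrary sequences.

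Let $s_0=|\log\rho_0|$, and write $P^a=y^3+\sum_{i\le2}a_iy^i$. By \eqref{eq:init}, $M_{s_0}$ is $\eps_j$-flat in every ball, and its limit is $u_{P^a}$, with $a$ replaced by its limit. Choose smooth functions $\psi_0,\dots,\psi_3$, compactly supported in $B_1$ away from the axis, with $\int_\Cb u_{y^i}\psi_l=1$ if $i=l$ and $0$ otherwise. Set
$$m_l(s)=\int d(x)\,\psi_l(X)\,d\mu_{M_s},\qquad \ab_M(s)=\frac{(m_0,m_1,m_2)(s)}{m_3(s)} .$$

\begin{definition}[Exit time]
For $M\in\Mc(a)$, let $s^*(M)\in[s_0,+\infty]$ be the first time $s\ge s_0$ at which $|(m_0,m_1,m_2)|\ge\kappa m_3$. If it is finite, we set $\eb(M)=\ab_M(s^*)$.
\end{definition}

\subsection{Control up to the exit time.}

\begin{lemma}[Bootstrap]\label{lem:boot}
Let $\kappa$ be small and $j$ large, and let $s\in[s_0,s^*]$ be finite. Then $0<m_3(s)\simeq D(M_s)\lesssim\eps_j$. The sequence $M_s$ is $m_3(s)$-flat in every ball, with limit $u_{P^{\ab}}$, where $\ab=\lim\ab_M(s)$ and $|\ab|\le2\kappa$. Moreover, $c(s)=\langle\Pi(M_s),u_{y^3}\rangle$ satisfies
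\begin{equation}\label{eq:c}
c(s)\simeq D(M_s),\qquad c(s)-c(s+1)\simeq c(s)^{4/3}.
\end{equation}
\end{lemma}

\begin{proof}
We assume in addition that $D(M_{s'})\le\sqrt{\eps_j}$ for $s'\in[s_0,s]$, and we improve this bound. As in Step 1 of Proposition \ref{prop:profile}, continuity in $s'$ shows that $M_{s'}\to\Cb$ with multiplicity one.

For small $\kappa$, the ratio $D(M_{s_0+\ell})/D(M_{s_0})$ is close to $1$, hence larger than $\Lambda^{-1}$. Iterating Lemma \ref{lem:three} and using \eqref{eq:scal}, we get
$$D(M_{s-\tau})\lesssim e^{\alpha\tau/2}D(M_s)\qquad\text{for }0\le\tau\le s-s_0 .$$
By the description of $M_{s_0}$, the same bound holds for each fixed $\tau\geq0$ when $j$ is large. Thus $M_s$ is $D(M_s)$-flat in every ball, and its limit has no component of degree greater than one. This limit has norm one and is invariant under $O(p+1)\times O(q+1)$. By Lemma \ref{lem:jac}, it is $u_P$ with $P\ne0$ and $\deg P\le3$.

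The coefficients of $P$ are the limits of $m_l(s)/D(M_s)$. Since $s\le s^*$, $P$ is a positive multiple of $P^\ab$ with $|\ab|\le2\kappa$. The first estimate of \eqref{eq:c} now follows from \eqref{eq:mod1}. The second follows from \eqref{eq:mod2} with $Q=y^3$: the integral there is positive for $\ab=0$ because $b>0$, hence also for $|\ab|\le2\kappa$ if $\kappa$ is small.

Therefore $c$ decreases along $s_0+\mathbb N$. With \eqref{eq:scal}, this gives $D(M_{s'})\lesssim\eps_j$ on $[s_0,s+1]$, which closes the bootstrap.
\end{proof}

By Lemma \ref{lem:boot}, for finite $s\in[s_0,s^*]$ and $\tau\in[0,1]$,
\begin{equation}\label{eq:out}
\ab_M(s+\tau)=\operatorname{diag}(e^{3\tau},e^{2\tau},e^\tau)\,\ab_M(s)+o(1).
\end{equation}
The next lemma replaces uniqueness for the Plateau problem.

\begin{lemma}[Minimizers with the same boundary]\label{lem:same}
If $M,M'\in\Mc(a)$ have finite exit times, then $\eb(M)=\eb(M')+o(1)$.
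\end{lemma}

\begin{proof}
Let $s_1$ be the smaller exit time, $\rho_1=e^{-s_1}$, and $\delta=\max\{D(M_{s_1}),D(M'_{s_1})\}$. For $X\in M$, set $w(X)=\operatorname{dist}(X,M')$. We claim that
\begin{equation}\label{eq:w}
r^{5/2}w\lesssim\delta\rho_1^{7/2}\qquad\text{on }M\cap\{|X|\ge\rho_1,\ |y|\le\pi/2\}.
\end{equation}

\noindent\textbf{Step 1: Rescaling at a maximum point.} Suppose that \eqref{eq:w} fails along a sequence. Let $X_j=(x_j,y_j)$ be a point where the left hand side is largest, and let $r_j=|x_j|$. By Proposition \ref{prop:profile}$(i)$, $r^2w\lesssim\delta\rho_1^3$ in $B_{R\rho_1}$ for each fixed $R$. Hence $|X_j|/\rho_1\to\infty$. By the symmetry $y\mapsto\pi-y$, the restriction $|y|\le\pi/2$ does not create a boundary. We translate $M$ and $M'$ by $-(0,y_j)$ and dilate them by $1/r_j$.

If $r_j\gtrsim|X_j|$, both hypersurfaces converge to $\Cb$, or to a piece $\Cb\cap\{r\le R\}$. Near the rescaled point $X_j$ the convergence is smooth, up to the common boundary if there is one.

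Suppose that $r_j\ll|X_j|$. For small $\kappa$, we have $P^\ab(\pm1)\ne0$, and $|v_a(0,y)|\simeq|y|^3$ for $\rho_0/2\le|y|\le\pi/2$. We use Lemma \ref{lem:boot} if $|X_j|\le\rho_0$, and \eqref{eq:init} otherwise. In any ball of radius $o(|X_j|)$ around $(0,y_j)$, we find
$$T=t_j(1+o(1))\ \text{ on }M,\qquad T=t_j'(1+o(1))\ \text{ on }M',\qquad t_j,t_j'\ne0 .$$
Since $X_j\in M$, $t_j/r_j^3$ is bounded. So is $t_j'/r_j^3$. Otherwise $w(X_j)\gg r_j$, and $r^{5/2}w$ would be larger at a nearby point of $M$ with $r=2r_j$. By Proposition \ref{prop:profile}, the rescaled hypersurfaces converge to some $H_t\times\R$ and $H_{t'}\times\R$. By the choice of $X_j$, the distance between these is $O(r^{-5/2})$. In view of \eqref{eq:ht}, $t=t'$.

\smallskip
\noindent\textbf{Step 2: The linearized problem.} In all cases, the rescaled $M'$ is locally a graph over the rescaled $M$, and the graph function tends to $0$. Dividing it by $w(X_j)/r_j$, we obtain in the limit a Jacobi field $W$. It satisfies $|W|\le r^{-5/2}$, with equality at one point, and it vanishes on the boundary if there is one.

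On $\Cb$, this contradicts the maximum principle, because $Lr^{-5/2}=-\frac14r^{-9/2}<0$. On $H_t\times\R$ with $t\ne0$, the quotient $W/|x\cdot\nu|$ solves an elliptic equation with no term of order zero. It tends to $0$ as $r\to\infty$, uniformly in $y$. After translating in $y$ and passing to the limit, it attains a nonzero extremum. This is again impossible, and \eqref{eq:w} is proved.

\smallskip
\noindent\textbf{Step 3: Conclusion.} The sequences $M_{s_1}$ and $M'_{s_1}$ are $\delta$-flat in every ball. Their limits $u_P$ and $u_{P'}$ are not both zero. By \eqref{eq:w}, the polynomial $r^2(u_P-u_{P'})$ tends to $0$ as $r\to\infty$. Hence $P=P'$, and $\ab_M(s_1)=\ab_{M'}(s_1)+o(1)$. By \eqref{eq:out}, the two exit times differ by $o(1)$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}.}
Fix $j$ large. Suppose that $s^*(M)$ is finite for all $a$ and all $M\in\Mc(a)$. For each $a$, choose $M^a\in\Mc(a)$. We claim that $a$ has a neighborhood $U_a$ such that
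\begin{equation}\label{eq:pos}
\eb(M^a)\cdot\eb(M)>0\qquad\text{for all }a'\in U_a\text{ and }M\in\Mc(a').
\end{equation}
Indeed, let $a^{(l)}\to a$ and $M^{(l)}\in\Mc(a^{(l)})$. Along a subsequence, $M^{(l)}\to M'\in\Mc(a)$, and the functions $m_0,\dots,m_3$ converge locally uniformly in $s$. By \eqref{eq:out}, $|\ab_{M'}(s^*(M')+1)|>\kappa$. So, along a further subsequence, $s^*(M^{(l)})\to s^*(M')+\tau$ for some $\tau\in[0,1]$. By \eqref{eq:out} and Lemma \ref{lem:same},
$$\lim_{l\to\infty}\eb(M^{(l)})=\operatorname{diag}(e^{3\tau},e^{2\tau},e^\tau)\,\eb(M^a)+o(1).$$
Since $|\eb(M^a)|\ge\kappa$, this proves \eqref{eq:pos}.

Let $(\chi_i)$ be a partition of unity on $\{|a|\le2\kappa\}$, subordinate to finitely many sets $U_{a^i}$, and let
$$F(a)=\sum_i\chi_i(a)\,\eb(M^{a^i}).$$
The map $F$ is continuous, and $F(a)\cdot\eb(M)>0$ for all $M\in\Mc(a)$. In particular it does not vanish. By Brouwer's theorem, $-2\kappa F/|F|$ has a fixed point $a$. Then $|a|=2\kappa$, so that $s^*(M)=s_0$ and $\eb(M)=a+o(1)$ for $M\in\Mc(a)$. Since $F(a)$ is a negative multiple of $a$, we get $F(a)\cdot\eb(M)<0$, a contradiction.

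Hence some area minimizing $M$ has $s^*(M)=+\infty$. By \eqref{eq:c}, $D(M_s)\simeq s^{-3}$ as $s\to+\infty$. Thus $\Cb$ is the tangent cone of $M$ at $0$, with multiplicity one, and alternative $(i)$ of Theorem \ref{thm:1} fails. This proves Theorem \ref{thm:2}. \qed

\appendix
\section{Proof of Lemma \ref{lem:tail}.}\label{ap:A}

Let $p+q=6$. It is enough to study $H_1$ for $(p,q)=(3,3)$, $(4,2)$ and $(2,4)$, since exchanging $p$ and $q$ exchanges the two sides of the cone.

\medskip
\noindent\textbf{Step 1: The phase plane.} The leaf $H_1$ is given by $|x''|=f(|x'|)$, where $f=f(\varrho)$ solves
$$\frac{f''}{1+f'^2}+\frac{pf'}{\varrho}=\frac qf,\qquad f(0)>0,\quad f'(0)=0 .$$
Set $\xi=\sqrt{q/p}\,\varrho/f$ and $\sigma=\sqrt{p/q}\,f'$, and let a dot denote $\varrho\frac{d}{d\varrho}$. Then
$$\dot\xi=\xi(1-\sigma\xi),\qquad\dot\sigma=(p+q\sigma^2)(\xi-\sigma).$$
The orbit leaves $(0,0)$ with $\sigma/\xi\to p/(p+1)$. It stays in $\{0<\sigma<\xi<1\}$ and tends to $(1,1)$, with $\xi$ increasing. In the variables $\epsilon=1-\xi$, $Z=\sigma-\xi^2$ and $Y=\epsilon+Z$, we have $Z<\xi\epsilon$ and
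$$\dot\epsilon=-\xi(1-\xi^3-\xi Z),\qquad\dot Z=-4Z+\Nc_1,\qquad\dot Y=-3Y+\Nc_0+\Nc_1,$$
where
\begin{align*}
\Nc_0&=(3+2\xi+\xi^2)\epsilon^2-(1+\xi)\epsilon Z,\\
\Nc_1&=\xi G_0\,\epsilon^2+G_1\,\epsilon Z-q(3\xi^2-\xi+Z)Z^2,\\
G_0&=p+(p-2)\xi+(p-4)\xi^2-q\xi^3,\qquad G_1=(q-2)(1+\xi+\xi^2)+3q\xi^3 .
\end{align*}
Note that $3\xi^2-\xi+Z\le2\xi^2$.

Since $\Nc_0$ and $\Nc_1$ are quadratic, $Y=Y_0\varrho^{-3}+O(\varrho^{-6})$ and $Z=Z_0\varrho^{-4}+O(\varrho^{-6})$, with the corresponding expansions for the derivatives. The graph function of $H_1$ satisfies $h_1/r=\frac{\sqrt{pq}}6\epsilon+O(\epsilon^2)$, and $r=\sqrt{6/p}\,\varrho\,(1+O(\epsilon))$. As $h_1\sim r^{-2}$, we have $Y_0>0$. We obtain \eqref{eq:tail} with
$$b_+=\Big(\frac6{\sqrt{pq}}\Big)^{\frac13}\beta_{p,q},\qquad b_-=\Big(\frac6{\sqrt{pq}}\Big)^{\frac13}\beta_{q,p},\qquad\beta_{p,q}=\lim_{\varrho\to\infty}F,\qquad F=\frac Z{Y^{4/3}} .$$
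We shall use the identity
\begin{equation}\label{eq:F}
Y^{7/3}\dot F=\Big(\epsilon-\frac Z3\Big)\Nc_1-\frac43Z\Nc_0 .
\end{equation}

For $(p,q)=(3,3)$, we have $G_0\ge0$, and $Z>0$ initially. Hence $Z$ stays positive and $\dot Z\ge(-4+O(\epsilon))Z$. This gives $Z_0>0$, and so $\beta_{3,3}>0$. It remains to show that $\beta_{4,2}+\beta_{2,4}>0$.

\medskip
\noindent\textbf{Step 2: A comparison principle.} As a function of $z=\xi^2$, the quotient $U=\xi/\sigma$ solves
$$E[U]:=2z(U-z)U'+pU^3-(p+1)U^2+z\big((q+1)U-q\big)=0,\qquad U(0)=\frac{p+1}p .$$
Let $\bar U>z$ be smooth on $[0,1)$, with $\bar U(0)=U(0)$ and $E[\bar U]\ge0$. Then $z(U-\bar U)'\le-k(z)(U-\bar U)$, where $k$ is continuous and $k(0)=\frac{p+1}2>0$. Hence $U\le\bar U$, that is,
\begin{equation}\label{eq:Zlow}
Z\ge\frac\xi{\bar U}\,(1-\xi\bar U).
\end{equation}

\medskip
\noindent\textbf{Step 3: The case $(p,q)=(4,2)$.} For $\bar U=\frac54-\frac z5$, we compute $E[\bar U]=z^2(35-4z)/125\ge0$. At $\epsilon=0.2$, \eqref{eq:Zlow} gives $Z\ge0.073$. Since $F$ increases with $Z$ on $[0,\epsilon]$, we have $F>0.41$ there.

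Suppose that $F=0.4$ at some $\epsilon\le0.2$, and set $\tau=Z/\epsilon\in(0,1)$. Then $\tau(1+\tau)^{-4/3}=0.4\,\epsilon^{1/3}<0.234$, which forces $\tau<0.36$. For $\xi\ge0.8$,
$$\frac{\Nc_1}{\epsilon^2}\ge4\xi+2\xi^2-2\xi^4+6\xi^3\tau-4\xi^2\tau^2\ge3.6,\qquad\frac{\Nc_0}{\epsilon^2}\le6 .$$
By \eqref{eq:F}, $Y^{7/3}\dot F\ge(0.88\cdot3.6-8\cdot0.36)\,\epsilon^3>0$. Thus $F$ cannot go below $0.4$, and $\beta_{4,2}\ge0.4$.

\medskip
\noindent\textbf{Step 4: The case $(p,q)=(2,4)$.} Let $c=\frac1{28}$, $h=1-z$ and $\bar U=1+h(\frac12+cz)$. Then
$$\frac{E[\bar U]}{zh}=2cz+2c\bar U^2+c(3+2cz)(1-2z)-h\Big(\frac12+cz\Big)^2\ge\frac{26-57h+43h^2}{784}>0 .$$
Here we used $\bar U\ge1+\frac h2$, $z(1-2z)\ge-1$ and $(\frac12+cz)^2\le\frac14+(c+c^2)z$. Since
$$1-\xi\bar U=\epsilon\Big(\frac{\epsilon(2+\xi)}2-c\,\xi^3(1+\xi)\Big),$$
\eqref{eq:Zlow} shows that $Z\ge-\epsilon/14$ everywhere, and that $Z>0$ at $\epsilon=0.045$.

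Consider a point with $\epsilon\le0.045$ and $Z=-\tau\epsilon$, where $0\le\tau\le\frac1{14}$. There $G_0\ge-4\xi$ and $G_1\le18\xi^2$, so that
$$\Nc_1\ge-\xi^2\epsilon^2(4+18\tau+8\tau^2),\qquad\Nc_0\ge6\xi^2\epsilon^2,\qquad-\dot\epsilon\ge3\xi^2\epsilon .$$
From \eqref{eq:F} we get
$$\frac{dF}{d\epsilon}\le\frac{(1+\frac\tau3)(4+18\tau+8\tau^2)-8\tau}{3(1-\tau)^{7/3}}\,\epsilon^{-\frac13}\le2\epsilon^{-\frac13},$$
because the numerator is less than $5$ and $(1-\tau)^{-7/3}<1.2$. This holds wherever $F\le0$. Integrating, we find
$$\beta_{2,4}\ge-3\,(0.045)^{2/3}>-0.38 .$$
Together with Step 3, this gives $\beta_{4,2}+\beta_{2,4}>0$, and Lemma \ref{lem:tail} is proved. \qed

\end{document}
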